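# Density of cusps and geometrically finite maps on the boundaries of hyperbolic components

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove McMullen's conjecture that cusps are dense in the boundary of the central hyperbolic component of polynomials, in every degree. More generally, geometrically finite maps are dense in the boundary of every hyperbolic component of polynomials or of rational maps. Cusps are dense whenever the critical points lie in periodic Fatou components.

## 1. Introduction

Fix $d\ge2$. Let $M$ be one of the following: the space $\mathrm{Rat}_d$ of rational maps of degree $d$, the space of monic centered polynomials of degree $d$, or $\mathcal P_d=\{a_1z+\dots+a_{d-1}z^{d-1}+z^d\}$.

Critical points are counted with multiplicity, and for polynomials we do not count $\infty$. A point is *attracted* if its orbit tends to an attracting (possibly superattracting) cycle. A map is *geometrically finite* if every critical point in its Julia set has a finite orbit. A *cusp* is a geometrically finite map with a parabolic cycle.

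McMullen proved that cusps are dense in Bers' boundary of Teichmüller space [Mc1]. He conjectured [Mc2] that cusps are also dense in the boundary of the central hyperbolic component $\mathcal H_d\ni z^d$.

**Previous results.** The case $d=2$ is the main cardioid. Faught and Roesch described the boundary in the slice $az^{d-1}+z^d$ (see [Ro]). Luo [Luo] classified the geometrically finite maps on $\partial\mathcal H_d$. Gao–Wang–Wang [GWW] constructed large families of Misiurewicz maps on the boundaries of bounded polynomial components, and Gao–Zeng [GZ] characterized the subhyperbolic polynomials in the closures of such components.

The best density result I know for $d\ge3$ is due to Cao–Wang–Yin [CWY2] and uses their rigidity theorem [CWY1]. They show that cusps are dense in a subset of $\partial\mathcal H_d$ of full Hausdorff dimension. That subset misses the *singular boundary* $\{|f'(0)|=1\}$, and they note that it is not dense when $d\ge4$.

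**New results.**

**Theorem A.** *Let $\mathcal H$ be any hyperbolic component of $M$. Geometrically finite maps with exactly one unattracted critical point are dense in $\partial\mathcal H$. In particular, exactly one critical point is unattracted on an open dense subset of $\partial\mathcal H$.*

**Theorem B.** *If all critical points of the maps in $\mathcal H$ lie in periodic Fatou components, then cusps are dense in $\partial\mathcal H$.*

**Corollary C (McMullen's conjecture).** *Cusps are dense in $\partial\mathcal H_d$ for every $d$. For $d\ge3$, the singular boundary is nowhere dense in $\partial\mathcal H_d\subset\mathcal P_d$.*

Theorem B also applies to the polynomial shift locus, and to the component of $z^d$ in $\mathrm{Rat}_d$, which is the analogue of quasi-Fuchsian space. Some hypothesis is to be expected, since the capture components studied in [CWY0] have no parabolic boundary maps.

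**Method.** We use no puzzles and no combinatorial rigidity. If the attracting cycles survive on the boundary, we rescale critical orbits at a point where a round parameter disk touches the boundary (§4). This yields a boundary parameter at which one critical point is preperiodic. A discreteness lemma (§3) then forces the other unattracted critical points to be preperiodic too (§5). Cusps are constructed in §6. If instead a cycle becomes indifferent on an open piece of the boundary, Siegel disks and Privalov's theorem show that it attracts only one critical point (§7).

Several ideas are adapted from earlier work:

- counting inverse branches [Ly], and Levin's treatment of local symmetries [Le];
- similarity between parameter and dynamical planes [Tan], [JX];
- quadratic-like returns near Misiurewicz parameters [Mc4];
- radial limits of linearizers [Yo], and parabolic explosion [Ch].

## 2. Tools

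Write $D(r)=\{|z|<r\}$, $\mathbb D=D(1)$ and $J=J(f)$. The letter $\mathcal A$ denotes the full basin of an attracting cycle, so $\partial\mathcal A=J$. A point is *postcritical* if it equals $f^n(c)$ with $c$ critical and $n\ge1$. *Marked* means depending holomorphically on the parameter. For a marked attracting cycle, the set $\{(t,z):z\in\mathcal A_t\}$ is open.

We use the classification of Fatou components and Sullivan's theorem that none wanders. Fatou components are regular for the Dirichlet problem, because Julia sets are uniformly perfect. We also use the following results.

**(T1)** [Mc3, Ch. 4]. For a holomorphic family, the following are equivalent: the Julia set moves holomorphically (*stability*); the critical orbits form normal families; the periods of attracting cycles are locally bounded. Hyperbolic parameters are open and closed among stable ones.

**(T2)** [MS]. In a holomorphic family, the quasiconformal conjugacy class is locally constant on an open dense set. Suppose every critical point of $f$ is attracted or preperiodic. Then the dimension of the class of $f$ in moduli space is at most the number of attracted critical points.

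**(T3)** [PZ, Complement to Theorem A]. Let $U$ be a periodic component of $\mathcal A$. Periodic points accessible from $U$ along invariant curves are dense in $\partial U$.

Only finitely many periodic points are postcritical or nonrepelling. So (T3) gives a repelling point $p=f^q(p)$ that is not postcritical, its Poincaré function $P:\mathbb C\to\widehat{\mathbb C}$, and a curve $\gamma:\mathbb R\to\mathbb C^*$ with $P\circ\gamma\subset U$ and
$$P(0)=p,\quad P'(0)\ne0,\quad P(\mu u)=f^q(P(u)),\quad \gamma(x+1)=\gamma(x)/\mu, \tag{2.1}$$
where $\mu=(f^q)'(p)$.

**(T4)** [Pr]. Suppose a simply connected immediate attracting basin has boundary of Hausdorff dimension $1$. Then $f$ is conjugate to a Blaschke product or is a $2:1$ factor of one. In particular $J$ is a circle or a circular arc. We call maps with such a Julia set *exceptional*.

**(T5)** (See [DF].) A holomorphic family has a Green current $T$ in the $(t,z)$-space. It is positive and closed, has continuous local potentials, and is multiplied by $d$ under pullback by $(t,z)\mapsto(t,f_t(z))$. Its slices are the measures of maximal entropy. Its pullbacks by holomorphic curves are therefore measures without atoms, and they depend continuously on the curve.

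**(T6)** (Privalov; see [Po, Ch. 6].) Suppose a holomorphic function is bounded in Stolz angles at almost every point of a circular boundary arc. Then it has nontangential limits almost everywhere on that arc. If these limits vanish almost everywhere, the function is zero.

## 3. Three lemmas about one map

**Lemma 3.1.** *Let $\psi:D\to\widehat{\mathbb C}$ be a nonconstant holomorphic map on a domain, and let $\Omega\ne D$ be a component of $\psi^{-1}(\mathcal A)$. Let $\beta$ be a curve in a periodic component $U$ of $\mathcal A$, landing at a point $y\in J$ that is not postcritical. Then some $f^k\circ\psi$ has a univalent inverse branch near $y$ that sends a tail of $\beta$ into $\Omega$.*

*Proof.* Choose $k_0$ with $f^{k_0}\psi(\Omega)\subset U$. Since $J$ is perfect, $\partial\Omega\cap D$ has no isolated points. So $f^{k_0}\psi$ is locally univalent at one of its points, and we use it as a coordinate there. We may thus assume that $\psi=\mathrm{id}$, that $D$ is a disk centered on $\partial\Omega$, and that $\Omega\subset U$ is a union of components of $\mathcal A\cap D$.

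Let $\Omega'$ be a component of $\Omega\cap\frac12D$, and let $\omega$ be its harmonic measure at a point $z_0$. Since $\Omega'$ has a regular boundary point inside $\frac12D$, we have $\omega_0:=\omega(\partial U)>0$.

Let $F$ be an iterate of $f$ with $F(U)=U$, let $a\in U$ be its fixed point, and let $g$ be the Green function of $U$. Then
$$g(F(z),w)=\sum_{w'\in U,\ F(w')=w}g(z,w').$$
Call $g(a,w)$ the *weight* of $w$. Taking $z=a$ shows that the weights of the preimages of $w$ in $U$ add up to the weight of $w$. Now take $w=a$. We have $\deg F|_U\ge2$, and Green functions with different poles are comparable near $\partial U$. So there is $\theta<1$ with $g(a,z)\le\theta\, g(a,F(z))$ outside a small forward invariant neighborhood of $a$. Also fix $C_0$ with $g(z_0,\cdot)\le C_0\,g(a,\cdot)$ near $\partial U$.

Choose $l$ with $2\deg F\cdot\sum_{i\ge l}\theta^i<\omega_0/C_0$. Take a small disk $D_0$ centered at $y$ containing no critical value of $F^l$. Take a tail of $\beta$ in $\frac12D_0$ and a closed disk $E\subset U\cap\frac12D_0$ meeting it. Averaging over $w\in E$, set
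$$u=\operatorname{avg}\,g(\cdot,w),\qquad \sigma_k=\operatorname{avg}\sum_{w'\in U,\ F^k(w')=w}g(a,w')\,\delta_{w'}.$$
The function $u$ is continuous on $\overline U$ and zero on $\partial U$, and $\sigma_k$ has mass $u(a)$. The Riesz formula in $\Omega'$ gives
$$u(F^kz_0)=\operatorname{avg}\sum_{w'\in\Omega',\ F^k(w')=w}g_{\Omega'}(z_0,w')+\int u\circ F^k\,d\omega .$$
The left side tends to $u(a)$, and the integral tends to $(1-\omega_0)u(a)$. Hence
$$\liminf\sigma_k(\Omega')\ge\omega_0\,u(a)/C_0.$$

Pull $D_0$ back step by step. Univalence is first lost when we pull back a univalent component of some level $i\ge l$ that contains a critical value of $F$. There are fewer than $2\deg F$ such components at each level. Each carries mass at most $\theta^iu(a)$, as do all its descendants of level $k$ together. By the choice of $l$, the univalent components of $F^{-k}(D_0)$ therefore carry a part of $\sigma_k(\Omega')$ that is bounded below.

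Each of these components has mass at most $\theta^ku(a)$. So the number of univalent branches $\chi$ of $F^{-k}$ on $D_0$ with $\chi(E)\cap\Omega'\neq\emptyset$ tends to infinity. Their images are disjoint. By Koebe's theorem, one of them satisfies $\chi(\frac12D_0)\subset D$. It maps the union of $E$ and the tail of $\beta$ to a connected subset of $\mathcal A\cap D$ meeting $\Omega$. ∎

**Lemma 3.2.** *Let $\psi:\mathbb D\to\widehat{\mathbb C}$ be holomorphic. If $\psi$ maps the upper half-disk $\mathbb D^+$ into $\mathcal A$ and $(-1,1)$ outside $\mathcal A$, then $f$ is exceptional.*

*Proof.* Replace $f$ by an iterate and $\psi$ by some $f^k\psi$. Then $\psi(\mathbb D^+)$ lies in an invariant component $U$ with attracting fixed point $a$.

Suppose $\partial U$ is disconnected. Then there is a nonconstant harmonic function $h$ on $U$ with locally constant boundary values $0$ and $1$. Each $h\circ f^n\circ\psi$ takes values in $[0,1]$ and is identically $0$ or $1$ on $(-1,1)$. On $\mathbb D^+$ these functions tend to $h(a)\in(0,1)$. This contradicts the reflection principle.

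So there is a Riemann map $R:\mathbb D\to U$, and $b=R^{-1}fR$ is a Blaschke product that is expanding on the circle. By reflection, $I=R^{-1}\psi$ extends holomorphically across $(-1,1)$. For large $n$, the map $b^n\circ I$ sends $(-1,1)$ onto the circle. It is open, and $R\,b^nI=f^n\psi$ on $\mathbb D^+$. Hence $\partial U=f^n\psi((-1,1))$, which has dimension $1$. Apply (T4). ∎

Let $\Omega\subsetneq D$ be a nonempty open subset of a domain. Call a holomorphic map $\psi:D\to\widehat{\mathbb C}$ *adapted to $\Omega$* if $\Omega$ is a union of components of $\psi^{-1}(\mathcal A)$. Such a map is nonconstant.

**Lemma 3.3 (Discreteness).** *Suppose $f$ is not exceptional. If $\psi_k\to\psi$ locally uniformly and all these maps are adapted to $\Omega$, then $\psi_k=\psi$ for large $k$.*

*Proof.* Apply Lemma 3.1 to a component of $\Omega$ and the curve $P\circ\gamma$ of (2.1). We obtain $n$ and a local coordinate, centered at a point of $D$, in which $f^n\psi=P$ and a tail of $\gamma$ lies in $\Omega$. Near $0$ write $f^n\psi_k=P\circ\sigma_k$, where $\sigma_k\to\mathrm{id}$. It suffices to show that $\sigma_k=\mathrm{id}$ for large $k$.

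Put $O=P^{-1}(\mathcal A)$, and let $\Omega_*$ be its component containing $\gamma$. Both sets are invariant under multiplication by $\mu^{\pm1}$. For any integers $l_k\to\infty$,
$$T_k(u):=\mu^{l_k}\sigma_k(\mu^{-l_k}u)=u+\mu^{l_k}\sigma_k(0)+o(1)$$
locally uniformly on $\mathbb C$. Let $K$ be a continuum that meets a fixed compact piece of $\gamma$ and lies in a fixed disk. For large $k$, adaptedness gives
$$K\subset O\iff\mu^{-l_k}K\subset\Omega\iff T_k(K)\subset O. \tag{3.1}$$

*Step 1: $\sigma_k(0)=0$ for large $k$.* Suppose not, and let $\delta>0$ be small. Along a subsequence, choose $l_k$ so that $T_k(u)\to u+b$ with $\delta/|\mu|\le|b|\le\delta$.

Apply (3.1) to continua $K$ exhausting $\Omega_*$, and also to the continua $T_k^{-1}(K)$. This gives $\Omega_*\pm b\subset O$. For small $\delta$ both translates meet $\Omega_*$, so $\Omega_*+b=\Omega_*$.

The closed group of translations preserving $\Omega_*$ is thus not discrete, so it contains a real line. Since $\Omega_*\ne\mathbb C$, it is a strip or a half-plane. Lemma 3.2 shows that $f$ is exceptional, a contradiction.

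*Step 2.* Suppose $\sigma_k\ne\mathrm{id}$ along a subsequence. Apply Lemma 3.1 to $P|_{\mathbb C^*}$, the component $\Omega_*$ and the curve $P\circ\gamma$. It gives a point $u'\neq0$ and a curve $\gamma'\subset\Omega_*$ landing at $u'$. The fixed points of $\sigma_k$ are isolated, so we can choose $l_k\to\infty$ with $T_k(u')\ne u'$. By Step 1, $T_k\to\mathrm{id}$.

Let $D'$ be a small disk around $u'$, and let $\Omega'$ be the component of $O\cap D'$ containing a tail of $\gamma'$. By (3.1), $\mu^{-l_k}\Omega'$ meets $\Omega$, so it is a component of $\Omega\cap\mu^{-l_k}D'$. Hence $P\circ T_k$ and $P$ are adapted to $\Omega'$ on $D'$. Step 1 applies to these maps at $u'$ and gives $T_k(u')=u'$ for large $k$, a contradiction. ∎

## 4. Rescaling a critical orbit

Consider a one-parameter family $f_t$ with a marked attracting cycle and a marked critical point $c(t)$. Put
$$f=f_0,\qquad\mathcal A=\mathcal A_0,\qquad\xi_n(t)=f_t^n(c(t)),\qquad A=\{t:c(t)\in\mathcal A_t\}.$$

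A *self-similar access* at $0$ to an open set $W$ is a pair $(\Omega,\nu)$ with these properties:

- $|\nu|>1$, and $\Omega=\nu\Omega$ is a domain in $\mathbb C^*$;
- every compact $K\subset\Omega$ satisfies $\nu^{-j}K\subset W$ for large $j$.

A *rescaling limit* is a nonconstant locally uniform limit $\psi$, on a disk centered at $0$, of maps $\xi_{n_k}(\nu^{-j_k}z)$ with $j_k\to\infty$. For compact $K$, openness gives
$$\psi(K)\subset\mathcal A\ \Longrightarrow\ \nu^{-j_k}K\subset A\quad\text{for large }k. \tag{4.1}$$

**Lemma 4.1.** *Suppose $0\notin A$ and $(\Omega,\nu)$ is a self-similar access to $A$.*

*(a) Every rescaling limit maps the points of $\Omega$ in its domain into $\mathcal A$.*

*(b) There are integers $0=a_0\le a_1\le\cdots$ and rescaling limits $\psi_l(z)=f^{a_l}\psi_0(\nu^{-l}z)$ on $\mathbb D$. A subsequence of $(\psi_l)$ converges to a rescaling limit.*

*Proof.* Choose a neighborhood $B\Subset\mathcal A$ of the cycle and a compact set $B'\subset B$ with $f_t(\overline B)\subset B'$ for small $t$. We first show that every compact $K\subset\Omega$ has an integer $C$ with
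$$\xi_n(\nu^{-j}K)\subset B\qquad\text{for large $j$ and all }n\ge Cj. \tag{4.2}$$

Enlarge $K$ to a continuum meeting $\nu^{-1}K$. For small $t\in A$, the maps $\xi_n$ avoid three marked repelling periodic points. By Montel's theorem, the maps $\xi_n(\nu^{-j}z)$, for $n\ge0$ and large $j$, are equicontinuous on $K$.

If $\xi_n(\nu^{-j}z)\in B$, then $\xi_{n+1}(\nu^{-j}z)\in B'$. Hence $\xi_{n+1}(\nu^{-j}z')\in B$ for all $z'\in K$ within a fixed distance of $z$. So the entry times into $B$ at any two points of $\nu^{-j}K$ differ by a bounded amount. Consecutive sets $\nu^{-j}K$ intersect, and (4.2) follows.

(a) By Hurwitz's theorem, $\psi$ omits every repelling periodic point on $\Omega$. Since $\psi$ is open, it maps $\Omega$ into the Fatou set.

Suppose $x=\psi(z)\notin\mathcal A$ with $z\in\Omega$. The orbit closure $X$ of $x$ misses $\mathcal A$. Given $\varepsilon>0$, the classification of Fatou components gives $k_0$ with $\|Df^{k_0}\|<e^{\varepsilon k_0}$ on $X$, and hence near $X$. Therefore
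$$\operatorname{dist}(f_t^i(x),f^i(x))\le C_\varepsilon e^{\varepsilon i}|t|$$
as long as the right side is small.

By Hurwitz's theorem, $\xi_{n_k}(t_k)=x$ for some $t_k=\nu^{-j_k}z_k$ with $z_k\to z$. By (4.2), $f_{t_k}^{Cj_k}(x)\in B$. But if $\varepsilon C<\log|\nu|$, these points approach $X$. This is a contradiction.

(b) Let $\mathbf b$ be the pullback of $T$ by $t\mapsto(t,c(t))$. The pullback by $t\mapsto(t,\xi_n(t))$ is $d^n\mathbf b$. Let $\mathbf m$ be the measure of maximal entropy of $f$. For large $j$, let $N_j$ be the largest integer $n\in[0,j^2]$ with
$$d^n\,\mathbf b(D(|\nu|^{-j}))\le\tfrac12 .$$
The sequence $N_j$ is nondecreasing. Put $h_j(z)=\xi_{N_j}(\nu^{-j}z)$.

The family $(h_j)$ is normal on $\mathbb D$. Otherwise Zalcman's lemma and (T5) would give a nonconstant meromorphic function $\phi$ on $\mathbb C$ with $\phi^*\mathbf m(\mathbb C)\le\frac12$. This is impossible, since $\phi$ omits at most two values.

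We have $h_j(0)\notin\mathcal A$. By equicontinuity, $h_j(z_0)\notin B$ for a fixed small $z_0\in\Omega$ and all $j$. So (4.2) gives $N_j<Cj$. In particular the constraint $n\le j^2$ is inactive for large $j$, and
$$d^{N_j}\,\mathbf b(D(|\nu|^{-j}))>\tfrac1{2d}. \tag{4.3}$$

Since $N_j-(C+1)j\to-\infty$, there are $j_k\to\infty$ with $N_{j_k+l}-N_{j_k}\le(C+1)l$ for all $l\ge0$. Pass to a diagonal subsequence so that, for every $l$, this difference is eventually a constant $a_l$ and $h_{j_k+l}$ converges to a map $\psi_l$. Then $\psi_l(z)=f^{a_l}\psi_0(\nu^{-l}z)$.

The inequality $a_{l+1}-a_l\le C+1$ holds for $l=0$ and for infinitely many $l$. For such $l$, (4.3) gives
$$\psi_l^*\mathbf m\big(\overline{D(1/|\nu|)}\big)\ge\tfrac12d^{-C-2}.$$
So $\psi_0$ is nonconstant, and hence so is every $\psi_l$. Every limit of the $\psi_l$ along these indices is nonconstant too. Such limits exist by normality, and they are limits of maps $h_j$. ∎

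## 5. Preperiodic parameters on the boundary

Now let the parameter range over a disk $N$, on which the marked cycle stays attracting.

**Proposition 5.1.** *Let $W\ne N$ be a component of $A$. There are a point of $\partial W\cap N$, a local coordinate $t$ centered there, and an integer $n_0$ such that*
$$\xi_{n_0}(t)=P_t(t).$$
*Here $P_t$ is a holomorphic family of Poincaré functions of a repelling point, so $P_t(\mu_tu)=f_t^q(P_t(u))$.*

*Write $P=P_0$ and $\mu=\mu_0$. Some component $\Omega_*$ of $P^{-1}(\mathcal A_0)$ contains a curve $\gamma$ with $\gamma(x+1)=\gamma(x)/\mu$, and $(\Omega_*,\mu)$ is a self-similar access to $W$.*

*Proof.* Take a round disk in $W$ that touches $\partial W\cap N$, and put the point of contact at $t=0$. A half-plane $\Omega$, with $\nu=2$, is a self-similar access to $W$ there.

Lemma 4.1 gives a rescaling limit $\psi=\lim\xi_{n_k}(2^{-j_k}z)$ on $\mathbb D$. Let $\Omega_1$ be the component of $\psi^{-1}(\mathcal A)$ containing $\Omega\cap\mathbb D$. By (4.1), $0\notin\Omega_1$. By (4.1) and connectedness, every compact $K\subset\Omega_1$ satisfies $2^{-j_k}K\subset W$ for large $k$.

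Apply Lemma 3.1 to $\psi$, $\Omega_1$ and the data (2.1), and absorb the resulting iterate into $n_k$. Continue $P$ and $\mu$ holomorphically to $P_t$ and $\mu_t$. Near the point given by the lemma, the functions
$$z\mapsto P_t^{-1}(\xi_{n_k}(t)),\qquad t=2^{-j_k}z,$$
converge to the univalent function $P^{-1}\psi$. Inverting them gives univalent maps $t_k:D(\rho)\to N$, with $\rho$ fixed and $t_k\to0$ uniformly, such that
$$\xi_{n_k}(t_k(u))=P_{t_k(u)}(u).$$
After shifting the parameter of $\gamma$, we have $\gamma([0,\infty))\subset D(\rho/2)$, and $t_k(\gamma(0))\in W$ for large $k$.

Put $\mu^{(k)}=\mu_{t_k(0)}$ and $\gamma_k(x)=(\mu/\mu^{(k)})^x\gamma(x)$. Then $\gamma_k(x+1)=\gamma_k(x)/\mu^{(k)}$. By the Schwarz lemma, $\mu_{t_k(u)}/\mu^{(k)}=1+o(1)u$ as $k\to\infty$.

Let $x\ge0$, $u=\gamma_k(x)$ and $l=\lfloor x\rfloor$. Then $l|u|$ is bounded, so
$$\mu_{t_k(u)}^{\,l}\,u=\gamma(x-l)+o(1)\qquad\text{uniformly in }x.$$
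The set $P(\gamma([0,1]))$ is compact in $\mathcal A$. So for large $k$ the whole curve $t_k(\gamma_k([0,\infty)))$ lies in $A$. It starts in $W$, so it lies in $W$. Its endpoint $t_k(0)$ is not in $A$, so it lies on $\partial W$.

Fix such a $k$. Rename $u$, $n_k$, $\gamma_k$ as $t$, $n_0$, $\gamma$. With $t=\mu^{-j}z$, we have
$$\xi_{n_0+qj}(\mu^{-j}z)=P_t\big((\mu_t/\mu)^jz\big)\longrightarrow P(z). \tag{5.1}$$
Let $K\subset\Omega_*$ be a continuum meeting $\gamma$. For large $j$, the set $\mu^{-j}K$ lies in $A$ and meets $W$, so it lies in $W$. ∎

The next theorem holds in any one-parameter holomorphic family.

**Theorem 5.2.** *Let $c_1,\dots,c_m$ be marked critical points over a disk $N$. Let $A_i$ be the set where $c_i$ lies in the basin $\mathcal A^i_t$ of a marked attracting cycle. Suppose $W\neq N$ is a component of every $A_i$. Then, at some point of $\partial W\cap N$, every $c_i$ lands on a repelling cycle.*

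*Proof.* Apply Proposition 5.1 to $c_1$, and let $f=f_0$. Then $c_1$ lands on a repelling cycle. Fix $i$, and note that $0\notin A_i$.

Suppose $f$ is exceptional. Then $J$ is an arc, since it contains a critical point. The Fatou set is connected and equals $\mathcal A^i_0$, so $c_i\in J$. Critical points in $J$ map to endpoints of $J$, and so do the endpoints themselves. Thus $c_i$ is preperiodic. Every critical point is preperiodic or attracted, so the cycle it lands on is repelling.

Now suppose $f$ is not exceptional. Let $\xi_n$ denote the orbit of $c_i$, and use the access $(\Omega_*,\mu)$.

*Every rescaling limit $\psi$ on a disk $D$ is adapted to $\Omega_*\cap D$, for the basin $\mathcal A^i_0$.* By Lemma 4.1(a), $\psi$ maps $\Omega_*\cap D$ into the basin. Suppose it also mapped a closed disk $K$ centered on $\partial\Omega_*$ into the basin. Then $\mu^{-j_k}K$ would lie in $A_i$ and meet $W$, so it would lie in $W\subset A_1$. By (5.1) and Hurwitz's theorem, $P$ would omit $J$ on the interior of $K$. This contradicts $P(\partial\Omega_*)\subset J$.

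By Lemma 3.3, two of the maps $\psi_l$ in Lemma 4.1(b) coincide. So some rescaling limit $\psi=\lim\xi_{n_k}(\mu^{-j_k}z)$ on $\mathbb D$ satisfies
$$\psi(z)=f^a(\psi(\mu^{-s}z))\qquad\text{with }s\ge1. \tag{5.2}$$
Comparing leading terms shows that $a\ge1$ and that $\psi(0)$ is a repelling fixed point of $f^a$.

By Lemma 3.3, there is a small $\varepsilon>0$ with the following property. Every holomorphic map within $\varepsilon$ of $\psi$ on $D(\frac12)$ is nonconstant, and it equals $\psi$ if it is adapted. Put
$$H_{k,r}(z)=\xi_{n_k+ar}(\mu^{-j_k-sr}z).$$
We claim that for large $k$, every $H_{k,r}$ with $r\ge0$ is within $\varepsilon$ of $\psi$ on $D(\frac12)$.

Otherwise, along a subsequence, there is a first index $r_k\ge1$ at which this fails. The maps $H_{k,r_k-1}$ form a normal family on $D(\frac12)$. Their limits are rescaling limits within $\varepsilon$ of $\psi$, so they equal $\psi$. Now
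$$H_{k,r_k}(z)=f_t^a\big(H_{k,r_k-1}(\mu^{-s}z)\big),\qquad t=\mu^{-j_k-sr_k}z\to0 .$$
By (5.2), $H_{k,r_k}\to\psi$ uniformly on $D(\frac12)$, a contradiction.

Taking $z=0$, the whole $f^a$-orbit of $\xi_{n_k}(0)$ stays within $\varepsilon$ of the repelling point $\psi(0)$. Hence $\xi_{n_k}(0)=\psi(0)$. ∎

## 6. Producing a cusp

**Proposition 6.1.** *In Proposition 5.1, assume that $c$ is simple and that all other critical points are attracted throughout $N$. Assume also that $c(t)$ lies in a periodic Fatou component for $t\in W$. Then $\partial W\cap N$ contains a map with a parabolic cycle.*

*Proof.* Use the coordinate of Proposition 5.1, with $f=f_0$. Since $c$ is the only critical point in $J$, it is not postcritical, and $f^{n_0}$ has local degree two at $c$. So there is a local coordinate $w$ centered at $c(t)$, holomorphic in $t$, with
$$f_t^{n_0}(w)=P_t(w^2+t).$$
For $t=0$, the two curves $w=\pm\sqrt\gamma$ lie in $\mathcal A$ and land at $c$.

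*Step 1: one of these curves lies in a periodic Fatou component.*

Choose a union $B$ of small disks around the marked cycle with $f_t(\overline B)\subset B$ for small $t$. Choose it so that the orbits of the other critical points avoid $\partial B$ for small $t$. Let $U_t^k$ be the union of the components of $f_t^{-k}(B)$ that meet $B$. These sets exhaust the immediate basin. The set $U_t^k$ moves by an isotopy as long as $c(t)\notin\partial U_t^{k'}$ for all $k'\le k$.

Take a parameter $t_1$ on $\gamma$ close to $0$. Then $t_1\in W$, so $c(t_1)\in U^k_{t_1}$ for some $k$, whereas $c(0)\notin U_0^k$. Moving along $\gamma$ from $0$ to $t_1$, there is a first parameter $t_*$ at which $c(t_*)\in\partial U_{t_*}^{k'}$ for some $k'\le k$. Rename $k'$ as $k$.

Write $t_*=\mu^{-j}z_*$, with $z_*$ in a fixed fundamental piece of $\gamma$ close to $0$. Since $\xi_k(t_*)\in\partial B$, (5.1) shows that $k=n_0+qj+k_0$, where $k_0\ge0$ is bounded independently of $t_1$.

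Choose $x_*\in U_{t_*}^k$ very close to $c(t_*)$. Continue it to $x(t)$ as $t$ moves back to $0$, keeping $f_t^k(x(t))$ constant. This point never meets $\partial U^k_t$, so it stays in $U_t^k$. Put $u(t)=\mu_t^j(w(x(t))^2+t)$. As $t_1\to0$, we have $u(t_*)=z_*+o(1)$, and $f_t^{k_0}P_t(u(t))$ is constant along the path.

The maps $f_t^{k_0}P_t$ tend to the nonconstant map $f^{k_0}P$. Hence $u(t)=z_*+o(1)$ along the whole path, and $x(t)$ stays in the chart. For small $t_1$, the segment from $u(0)$ to $z_*$ therefore lies in $\Omega_*$. Its lift by $w\mapsto\mu^jw^2$ joins $x(0)\in U_0^k$ to one of the two curves inside $\mathcal A$. Call that curve $\gamma_c$.

*Step 2: return maps.*

Apply Lemma 3.1 to $P|_{\mathbb C^*}$, $\Omega_*$ and $\gamma_c$. We obtain $n_1$, a small disk $D=D(\delta)$ in the $w$-chart, and a univalent branch $S_t$ of $(f_t^{n_1}P_t)^{-1}$ near $\overline D$. Shorten $\gamma_c$ so that $\gamma_c\subset D$ and $S_0(\gamma_c)\subset\Omega_*$. Let $y$ be its initial point, and parametrize $\gamma$ so that $\gamma(0)=y^2$.

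Join $\gamma(0)$ to $S_0(y)$ by a path $\alpha\subset\Omega_*$. Since $S_0(0)\in\partial\Omega_*\setminus\{0\}$, there is $\eta>0$ such that $S_0(\overline{D(\eta)})$ misses $\gamma(\mathbb R)\cup\alpha\cup\{0\}$. In particular $|y|>\eta$.

Let $j$ be large. For $|s|\le\eta$, define $t=t(s)$ by
$$\mu_t^j\,t=S_t(s),\qquad\text{so that}\qquad\mu^jt(s)=S_0(s)+o(1).$$
In the $w$-chart, $f_t^{n_0+qj+n_1}$ restricts to the map
$$g_s(w)=S_t^{-1}\big(\mu_t^j(w^2+t)\big).$$
This is a proper map of degree two onto $D$, with critical value $s$. Its domain lies in a disk of radius $O(|\mu|^{-j/2})$ about $0$.

Let $\Gamma_s$ be the concatenation of four paths:

1. the segment from $y^2+t$ to $y^2$;
2. the curve $\gamma|_{[0,j]}$;
3. the path $\mu^{-j}\alpha$;
4. the segment from $\mu^{-j}S_0(y)$ to $\mu_t^{-j}S_t(y)$.

We have $(\mu_t/\mu)^i\to1$ uniformly for $i\le j$, so $P_t(\Gamma_s)\subset\mathcal A_t$. By the choice of $\eta$, the path $\Gamma_s$ avoids $t$. It therefore lifts to a curve $\beta_s=\sqrt{\Gamma_s-t}$ on $[0,1]$, holomorphic in $s$, with
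$$\beta_s(0)=y=g_s(\beta_s(1)),\qquad\beta_s\subset\mathcal A_t .$$
This curve lies within $o(1)$ of $\gamma_c\cup\{0\}$, and so it lies in $D$. Moreover,
$$|s|=\eta\ \text{ and }\ s\in\beta_s\quad\Longrightarrow\quad t(s)\in W. \tag{6.1}$$
Indeed, $s$ is then within $o(1)$ of a fixed compact piece of $\gamma_c$, so $\mu^jt(s)$ lies in a fixed compact subset of $\Omega_*$.

*Step 3: an invariant curve.*

Extend $\beta_s$ to a curve $R_s$ by lifting, with $g_s(R_s(x+1))=R_s(x)$. Let $x(s)\in(0,\infty]$ be the first time at which $R_s(x)=s$. The function $x(s)$ is lower semicontinuous. For $x<x(s)+1$, the point $R_s(x)$ is well defined, continuous in $(s,x)$ and holomorphic in $s$.

Let $Y=\{s:x(s)<\infty\}$. Then $t(Y)\subset A$. We claim that $t(Y)\subset W$.

Otherwise $x(s)$ has a finite minimum $x_0$ on the compact set $\{|s|\le\eta: t(s)\notin W\}$. Choose a minimizer $s_0$ of largest modulus. Since $|R_s(x)|<\eta$ for $x\ge1$, (6.1) gives $|s_0|<\eta$. Since $A\setminus W$ is open, $t(s)\notin W$ for $s$ near $s_0$.

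The function $R_s(x_0)-s$ vanishes at $s_0$. It does not vanish identically near $s_0$, because $|s_0|$ is maximal. By Hurwitz's theorem, $R_s(x)-s$ has a zero near $s_0$ for some $x<x_0$. This contradicts minimality and proves the claim.

*Step 4: the parabolic parameter.*

The fixed points of $g_s$ solve $\mu_t^jw^2=S_t(w)-S_t(s)$. By Rouché's theorem there are two of them, $w_\pm$. Rescaling $w$ by $\mu^{j/2}$ gives
$$\mu^j(w_+-w_-)^2\longrightarrow4\,(S_0(0)-S_0(s))\qquad(j\to\infty).$$
Fix a large $j$. The discriminant $(w_+-w_-)^2$ has a simple zero $s_*\in D(\eta)$, and $g_{s_*}$ has a parabolic fixed point.

Suppose $s_*\notin\overline Y$. Then the functions $s\mapsto R_s(n)$ are holomorphic and uniformly bounded near $s_*$. Let $w(s)$ be a subsequential limit.

The multiplier of $w_\pm$ is a nonconstant holomorphic function of $\sqrt{s-s_*}$, equal to $1$ at $s_*$. So one fixed point is attracting for an open set of $s$ near $s_*$. This new cycle must attract $c$, so $f_{t(s)}$ is hyperbolic for these $s$. The compact curve $\beta_s$ avoids the attracting cycles, so its successive lifts shrink to points. Hence $R_s(n+1)-R_s(n)\to0$.

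Thus $w(s)$ solves the fixed point equation on an open set, and therefore on a neighborhood of $s_*$. A holomorphic root is incompatible with a simple zero of the discriminant. So $s_*\in\overline Y$, and $t(s_*)\in\overline W$. This parameter is not hyperbolic, so it lies on $\partial W$. ∎

## 7. When a cycle becomes indifferent

Consider a holomorphic family $f_{\lambda,v}$ over $\Delta\times V$, where $\Delta$ is a small disk centered on the unit circle and $V$ is a ball. Assume the following.

- The critical points and three repelling periodic points are marked.
- A marked cycle has multiplier $\lambda$.
- All maps in $W=(\Delta\cap\mathbb D)\times V$ are hyperbolic.

Put one point of the cycle at $0$ and one repelling point at $\infty$. Let $F=F_{\lambda,v}$ be the first return iterate at $0$. On $W$, let $\kappa$ be the Koenigs function on the basin of $0$ under $F$, so that $\kappa\circ F=\lambda\kappa$ and $\kappa'(0)=1$.

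**Theorem 7.1.** *Let $x_1,x_2$ be marked points on critical orbits that are attracted to $0$ under $F$ on $W$. Put $\kappa_i=\kappa(x_i)$. Then*
$$\kappa_1(\lambda,v)\,\kappa_2(\lambda,v')=\kappa_1(\lambda,v')\,\kappa_2(\lambda,v)\qquad\text{for all }\lambda,v,v'.$$

*Proof.* Let $x$ be either point, and write $\xi_n=F^n(x)$. Let $\mathcal F$ be the family of maps on $W$ given by points of critical orbits and by repelling periodic points. It is normal by Montel's theorem.

Fix a Diophantine $\lambda_0\in\Delta\cap\partial\mathbb D$. The critical orbits are equicontinuous in $v$, uniformly as $\lambda\to\lambda_0$ in $\mathbb D$. So the family $v\mapsto f_{\lambda_0,v}$ is stable.

By Siegel's theorem, $F_{\lambda_0,v}$ has a Siegel disk $S_v$ around $0$. Let $\varphi_v:D(r(v))\to S_v$ be its linearization, with $\varphi_v'(0)=1$. By stability, $r$ is continuous and $\varphi_v(w)$ is holomorphic on $\{(v,w):|w|<r(v)\}$. We use $w$ as a coordinate for nearby $\lambda$ as well. Asymptotic estimates in $(v,w)$ are uniform on compact subsets of this domain.

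*Step 1: a trapping principle.* Let $X$ be a connected complex manifold. Consider holomorphic maps $(\lambda_j,v)$ into $W$, defined on sets exhausting $X$, with $\lambda_j\to\lambda_0$ and $v$ independent of $j$. Suppose that $h_j\in\mathcal F$ and $h_j(\lambda_j,v)\to h$.

**(H)** *If $h$ lies in $S_v$ at one point of $X$, then it does so at every point.*

Indeed, by Hurwitz's theorem $h$ avoids each repelling periodic point of $F_{\lambda_0,v}$. These are dense among the leaves of the holomorphic motion of the Julia set. By Hurwitz's theorem again, $h$ avoids every leaf. So it stays in the same moving Fatou component.

*Step 2: averaging.* Write $\lambda=\lambda_0e^\delta$. Then $F(w)=\lambda w\exp(\delta\,Y(\delta,v,w))$, where $Y$ is holomorphic and vanishes at $w=0$. The averages of $Y(0,v,\cdot)$ along the irrational rotation tend uniformly to $0$. Hence
$$F^n(w)=\lambda^nw\,\exp(o(n|\delta|))\qquad\text{as }n\to\infty,\ n\delta\to0. \tag{7.1}$$

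Fix a Stolz angle at $\lambda_0$ and $s<r(v)$. For a fixed large $n$, and $\lambda$ in the angle near $\lambda_0$, the map $F^n$ is univalent on $D(s)$ and satisfies
$$|F^n(w)|\le|\lambda|^{n/2}|w|. \tag{7.2}$$
So $\kappa\circ\varphi_v$ is univalent on $D(s)$. Its limits commute with the rotation. Therefore
$$\kappa\circ\varphi_v\to\mathrm{id}\qquad\text{as $\lambda\to\lambda_0$ nontangentially.} \tag{7.3}$$

*Step 3: boundary values.* Let $n(\lambda)$ be the first time at which $\xi_n$ enters $\varphi_v(D(s/2))$. The maps $\xi_n(\cdot,v)$ are equicontinuous for the hyperbolic metric of $\Delta\cap\mathbb D$. So $\xi_{n(\lambda)}(\lambda',v)\in\varphi_v(D(s))$ whenever $\lambda'$ is within a fixed small hyperbolic distance of $\lambda$. In the Stolz angle, (7.2) then gives
$$n(\lambda')\le n(\lambda)+C/(1-|\lambda'|).$$
Summing a geometric series along segments toward $\lambda_0$ gives $n(\lambda)\le C'/(1-|\lambda|)$. After this time the orbit stays in $\varphi_v(D(s))$.

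Since $\kappa(x)=\lambda^{-n}\kappa(\xi_n)$, the function $\kappa(x)$ is bounded in every Stolz angle at $\lambda_0$, locally uniformly in $v$. Apply (T6) for a countable dense set of $v$, and then Vitali's theorem. For almost every $\lambda_0$, the function $\kappa(x)$ has a nontangential limit $\kappa^*(v)$, holomorphic on $V$. Fix such a $\lambda_0$. We will prove that
$$|\kappa^*(v)|/r(v)\ \text{ is independent of }v. \tag{7.4}$$

First, $|\kappa^*|\le r$. Consider the maps $\zeta\mapsto\xi_j(\lambda_0e^{-\zeta/j},v)$ for $\operatorname{Re}\zeta>0$. By the bound on $n(\lambda)$, any limit lies in $S_v$ for large real $\zeta$. By (H) it does so for all $\zeta$. Then (7.3) gives $e^{-\zeta}|\kappa^*(v)|<r(v)$ for every $\zeta>0$.

If $|\kappa^*|\equiv r$, then (7.4) holds. Otherwise choose $v$ and $s$ with $|\kappa^*(v)|<s<r(v)$. By (7.3), on a final segment of the radius ending at $\lambda_0$, no $\xi_n$ meets $\varphi_v(\partial D(s))$. Some $\xi_n$ lies inside this curve at the start of the segment, so it stays inside. By (H), for all $v\in V$ we have
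$$\xi_n(\lambda_0,v)=\varphi_v(w_0(v)),\qquad\text{where }w_0=\lambda_0^n\kappa^* .$$
By symmetry and continuity, it now suffices to prove
$$\frac{|w_0(v)|}{|w_0(v_0)|}\le\frac{r(v)}{r(v_0)}\qquad\text{whenever }w_0(v_0)\ne0. \tag{7.5}$$
Fix such a $v_0$. Put $s_1=|w_0(v_0)|$, and take any $s_2\in(s_1,r(v_0))$.

*Step 4: periodic points crossing the Siegel disk.* Let $p/q$ run through the convergents of the rotation number. Put $\lambda=e^{2\pi ip/q}e^{-\zeta/q^2}$, with $|\zeta|\le2$. By (7.1),
$$F^q(w)=w\exp\Big(-\frac{\zeta-E(\zeta,v,w)}q\Big),$$
where $E$ is holomorphic, vanishes at $w=0$, and tends to $0$ as $q\to\infty$.

The equation $\zeta=E$ has a unique solution $\zeta=\ell(v,w)$ in $\mathbb D$. The function $\ell$ is holomorphic, vanishes at $w=0$, and tends to $0$. A point $w\ne0$ is fixed by $F^q$ exactly when $\zeta=\ell(v,w)$. In particular $\ell(v,\cdot)\not\equiv0$. The multiplier of this fixed point is
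$$m=1+(1-E_\zeta)\,w\ell_w/q .$$
If $\operatorname{Re}\zeta>0$, the fixed point is repelling. Indeed, its period tends to infinity with $q$, while the maps in $W$ are hyperbolic with attracting cycles of bounded period.

Since $\ell(v_0,\cdot)$ is open, there is $w$ with $0<|w|<s_1$ and $\ell(v_0,w)>0$. Continue this repelling point to $z(\zeta,v)$ over $\{\operatorname{Re}\zeta>0,\ |\zeta|<1\}\times V$. Write $w(\zeta,v)$ for its coordinate where this is defined.

Let $\zeta$ increase along the real axis. Since $\ell\to0$, there is a first value $\zeta_2=o(1)$ with $|w(\zeta_2,v_0)|=s_2$. Let $\zeta_1$ be the last earlier value with $|w(\zeta_1,v_0)|=s_1$.

Let $\zeta\in[\zeta_1,\zeta_2]$, and let $v$ lie in a compact set. By (H) and Hurwitz's theorem, for large $q$ the points $(v,w(\zeta,v))$ stay in a compact subset of $\{0<|w|<r(v)\}$. There,
$$\partial_\zeta\log w=\frac1{w\ell_w}=(1+o(1))\,\Pi,\qquad \Pi:=\frac1{2q}\cdot\frac{m+1}{m-1}. \tag{7.6}$$
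Here $m=m(\zeta,v)$ is the multiplier of $z(\zeta,v)$. So $\Pi$ is holomorphic on the whole half-disk, and $\operatorname{Re}\Pi>0$.

*Step 5: these points do not spiral.* Fix $v$. We first show that $\zeta_2\Pi(\zeta_2)\to0$.

Let $b$ be a limit of the maps $\tau\mapsto w(\zeta_2\tau,v)$ on $|\tau-1|<1$. These are defined on compact subsets for large $q$, by (H). Suppose $b$ is nonconstant. Then $\lambda_0^ib(1)=b(\tau')$ for some $i\ge1$ and $\tau'\ne1$. By Hurwitz's theorem, the $i$-th iterate of $z(\zeta_2,v)$ equals $z(\zeta_2\tau_q,v)$, where $\tau_q\to\tau'$. At this point $\ell$ would take both values $\zeta_2$ and $\zeta_2\tau_q$, which is impossible. So $b$ is constant, and (7.6) gives $\zeta_2\Pi(\zeta_2)\to0$.

Any holomorphic function $H$ on $\mathbb D$ with positive real part satisfies
$$\int_{-1}^0|\operatorname{Im}H(x)|\,dx\le(1+2\pi)|H(0)|.$$
This follows from the Herglotz formula. The imaginary part of its kernel is bounded in modulus by $2|\sin\alpha|/((x-\cos\alpha)^2+\sin^2\alpha)$, whose integral in $x$ is at most $2\pi$. Applying this to $\Pi$ on $|\zeta-\zeta_2|<\zeta_2$ gives
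$$\int_{\zeta_1}^{\zeta_2}|\operatorname{Im}\Pi|\,d\zeta\to0 .$$

Integrate (7.6) over $[\zeta_1,\zeta_2]$. The real part of the left side is bounded and $\operatorname{Re}\Pi>0$, so $\int_{\zeta_1}^{\zeta_2}|\Pi|\,d\zeta=O(1)$. Taking imaginary parts now gives
$$\arg\big(w(\zeta_2,v)/w(\zeta_1,v)\big)\to0.$$
Pass to a subsequence along which $w(\zeta_i,\cdot)\to w_i$ on $V$, for $i=1,2$. The holomorphic function $w_2/w_1$ is real and positive. So it is the constant $s_2/s_1$.

*Step 6: conclusion.* For each fixed $i$, the repelling point $F^i(z(\zeta_1,v))$ never equals the attracted point $\xi_n$. By Hurwitz's theorem, $w_0/w_1$ is either constant or omits every $\lambda_0^i$. It has modulus $1$ at $v_0$, and the numbers $\lambda_0^i$ are dense in the circle. So it is constant.

Therefore $|w_0(v)|\,s_2/s_1=|w_2(v)|<r(v)$. Letting $s_2\to r(v_0)$ proves (7.5), and hence (7.4).

By (7.4), the holomorphic functions $\kappa_1^*$ and $\kappa_2^*$ are linearly dependent for almost every $\lambda_0$. The difference of the two sides in the theorem thus has nontangential limit zero almost everywhere. By (T6) it vanishes identically. ∎

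## 8. Proofs of Theorems A and B and Corollary C

Let $N$ be a coordinate ball meeting $\partial\mathcal H$, and let $W$ be a component of $\mathcal H\cap N$. Then $\emptyset\ne\partial W\cap N\subset\partial\mathcal H$. We will find the required map in $\partial W\cap N$.

To *localize* means to replace $N$ by a smaller coordinate ball, or a product of balls, around a point of $\partial W\cap N$. We then replace $W$ by a component of its intersection with the new neighborhood.

By (T1), $N$ contains maps with attracting cycles of arbitrarily large period. So $N\not\subset\overline W$. It follows that $\partial W\cap N$ lies in no proper analytic subset, because the complement of such a subset is connected and dense.

After localizing, we may therefore assume that the critical points are simple and marked on $N$. We may also assume that three repelling periodic points, and all cycles that are attracting on $W$, are marked on $N$. After finitely many further localizations:

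- each of these cycles is either attracting on all of $N$, or indifferent on all of $\partial W\cap N$;
- each critical point is either attracted on all of $N$, or attracted at no point of $\partial W\cap N$. In the second case we call it *active*.

Boundary maps are not hyperbolic, so the number $m$ of active critical points is at least $1$.

**Case I: all these cycles are attracting on $N$.**

For each active $c_i$, the set $W$ is a component of the set where $c_i$ is attracted to its cycle. Let $Z\subset N$ be the set where every active critical point lands on a repelling cycle. By Theorem 5.2, every complex line meeting both $W$ and $N\setminus\overline W$ meets $Z\cap\partial W$. The maps in $Z$ are geometrically finite.

The set $Z$ is a countable union of proper complex submanifolds. If all of them had codimension at least two, a generic line would miss $Z$. So one of them is a hypersurface.

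Let $n$ be the number of critical points, which is also the dimension of the moduli space. By (T2), an open subset of this hypersurface lies in a single quasiconformal class. That class has dimension at most $n-m$ in moduli space. Hence $n-1\le n-m$, and $m=1$.

This proves Theorem A in Case I. Under the hypothesis of Theorem B, apply Proposition 6.1 on one of the lines above. It gives a map in $\partial W\cap N$ with a parabolic cycle. This cycle must attract the only active critical point, so the map is a cusp.

**Case II: some cycle is indifferent on $\partial W\cap N$.**

Its multiplier $\lambda$ is nonconstant. Localize at a point where $d\lambda\ne0$, so that $N=\Delta\times V$ with coordinates $(\lambda,v)$. The set $W$ is open and closed in $\{|\lambda|<1\}$. Hence $W=(\Delta\cap\mathbb D)\times V$, as in §7.

We use the standard deformation of an attracting basin. A quasiconformal deformation of its quotient torus pulls back to an invariant Beltrami differential on the basin. The resulting small deformations of the map are realized in $N$, and they leave the multipliers of the other attracting cycles unchanged.

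*This cycle attracts only one critical point on $W$.* Suppose it attracts two. No critical orbit relation holds on an open subset of $M$. Indeed, such a relation would hold throughout $M$. But it fails for $\varepsilon h$ with $\varepsilon$ small, where $h(z)=z+O(z^2)$ has distinct finite nonzero critical values, because $(\varepsilon h)^k(c)\sim\varepsilon^kh(c)$.

So at some point of $W$, the values $\kappa_1,\kappa_2$ define distinct points of the torus $\mathbb C^*/\lambda^{\mathbb Z}$. Move the second point by a diffeomorphism supported in a small disk avoiding the first. The resulting deformation fixes $\lambda$ and changes $\kappa_2/\kappa_1$. This contradicts Theorem 7.1.

*The other cycles are attracting on $N$.* Suppose another multiplier $\lambda'$ had modulus $1$ on $\{|\lambda|=1\}$. It would be independent of $v$ for $|\lambda|=1$, and hence for all $\lambda$. But deforming its basin changes $\lambda'$ and fixes $\lambda$.

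*The other critical points are not active.* Suppose one is. Fix $v$ and a Diophantine $\lambda_0$, and use the parameter $t$ with $\lambda=\lambda_0e^{it}$. The upper half-plane, with $\nu=2$, is a self-similar access to $W$ in this slice.

By Lemma 4.1 and (4.1), a rescaling limit of this critical orbit maps $\mathbb D^+$ into the corresponding basin and $(-1,1)$ outside it. By Lemma 3.2, $f_{\lambda_0,v}$ is exceptional. This is impossible, since it has a Siegel disk.

Now take $\lambda$ to be a root of unity. The map $f_{\lambda,v}\in\partial W$ has a parabolic cycle, which must attract the only active critical point. So this map is a cusp. Theorems A and B are proved.

For $\mathcal H_d$, all $d-1$ critical points lie in the immediate basin of one fixed point, so Theorem B applies. If $d\ge3$, Case II cannot occur. Hence that fixed point is attracting on an open dense subset of $\partial\mathcal H_d$. This proves Corollary C. ∎

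## References

- [CWY0] J. Cao, X. Wang, Y. Yin, *Boundaries of capture hyperbolic components*, arXiv:2206.07462.
- [CWY1] J. Cao, X. Wang, Y. Yin, *Boundary of the central hyperbolic component I: dynamical properties*, arXiv:2506.18487.
- [CWY2] J. Cao, X. Wang, Y. Yin, *Boundary of the central hyperbolic component II: boundary extension theorem*, arXiv:2509.07350.
- [Ch] A. Chéritat, *Recherche d'ensembles de Julia de mesure de Lebesgue positive*, thesis, Orsay, 2001.
- [DF] R. Dujardin, C. Favre, *Distribution of rational maps with a preperiodic critical point*, Amer. J. Math. 130 (2008).
- [GWW] Y. Gao, X. Wang, Y. Wang, *Boundaries of the bounded hyperbolic components of polynomials*, arXiv:2504.16496.
- [GZ] Y. Gao, J. Zeng, *Polynomials in molecules*, arXiv:2601.18605.
- [JX] Z. Ji, J. Xie, *DAO for curves*, arXiv:2302.02583.
- [Le] G. Levin, *Symmetries on Julia sets*, Mat. Zametki 48 (1990).
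- [Luo] Y. Luo, *On geometrically finite degenerations I: boundaries of main hyperbolic components*, arXiv:2101.07880.
- [Ly] M. Lyubich, *Entropy properties of rational endomorphisms of the Riemann sphere*, Ergodic Theory Dynam. Systems 3 (1983).
- [Mc1] C. McMullen, *Cusps are dense*, Ann. of Math. 133 (1991), 217–247.
- [Mc2] C. McMullen, *Rational maps and Teichmüller space*, Lecture Notes in Math. 1574 (1994), 430–433.
- [Mc3] C. McMullen, *Complex Dynamics and Renormalization*, Princeton Univ. Press, 1994.
- [Mc4] C. McMullen, *The Mandelbrot set is universal*, in *The Mandelbrot Set, Theme and Variations*, Cambridge Univ. Press, 2000.
- [MS] C. McMullen, D. Sullivan, *Quasiconformal homeomorphisms and dynamics III*, Adv. Math. 135 (1998).
- [Po] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.
- [Pr] F. Przytycki, *On the hyperbolic Hausdorff dimension of the boundary of a basin of attraction for a holomorphic map and of quasirepellers*, Bull. Polish Acad. Sci. Math. 54 (2006), 41–52.
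- [PZ] F. Przytycki, A. Zdunik, *Density of periodic sources in the boundary of a basin of attraction for iteration of holomorphic maps: geometric coding trees technique*, Fund. Math. 145 (1994); arXiv:math/9304217.
- [Ro] P. Roesch, *Hyperbolic components of polynomials with a fixed critical point of maximal order*, Ann. Sci. École Norm. Sup. 40 (2007).
- [Tan] Tan Lei, *Similarity between the Mandelbrot set and Julia sets*, Comm. Math. Phys. 134 (1990).
- [Yo] J.-C. Yoccoz, *Petits diviseurs en dimension 1*, Astérisque 231 (1995).
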